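\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\bC{\overline{\mathbb{C}}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\rk{\operatorname{rk}}
\def\ord{\operatorname{ord}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\hgt{\operatorname{ht}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark0}{Remark}
\newtheorem{question}{Question}[section]

\begin{document}
\title{Cartan's truncated second main theorem for slowly moving hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Cartan's second main theorem for holomorphic curves in $\PP^n$ remains true, with the same coefficient $q-n-1$ and the same truncation level $n$, when the hyperplanes are allowed to move slowly. So does Nochka's theorem on degenerate curves. For $n=1$ this is Yamanoi's theorem on small functions, of which we obtain a proof without covering surfaces.
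\end{abstract}

\section{Introduction}

Bloch~\cite{Bloch} proposed in 1926 that certain theorems of value distribution theory should survive a deformation of their data as long as the topological picture is preserved. He named this the principle of topological continuity. The standard test case is Nevanlinna's second main theorem~\cite{Nevanlinna}. In all theorems below, an inequality containing the term $o(T(r,f))$ is asserted as $r\to\infty$ outside a set of finite measure.

\begin{thmA}
Let $f$ be a transcendental meromorphic function and let $a_1,\dots,a_q\in\bC$ be distinct. Then
\begin{equation}\label{nev}
(q-2)T(r,f)\leq\sum_{j=1}^q\overline N(r,a_j)+o(T(r,f)).
\end{equation}
\end{thmA}

Here $\overline N(r,a_j)$ counts the solutions of $f=a_j$ without multiplicities. It is this truncation which shows that $f$ has at most four totally ramified values.

One way to deform the data is to enlarge the points $a_j$ to Jordan domains. This leads to the five islands theorem of Ahlfors~\cite{Ahlfors35}, which Bergweiler~\cite{Bergweiler} later derived from Theorem~A by means of Zalcman's rescaling lemma~\cite{Zalcman}. Bergweiler and Eremenko~\cite{BE} have shown that some of the finer results on totally ramified values withstand this deformation while others break down. Thus stability has to be examined case by case.

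Another way to deform the data is to let the points $a_j$ move. Nevanlinna asked whether Theorem~A holds for functions $a_j$ which grow more slowly than~$f$. Osgood~\cite{Osgood} and Steinmetz~\cite{Steinmetz} proved this without the truncation. The full answer was given by Yamanoi~\cite{Yamanoi}.

\begin{thmAA}
Let $f$ be a transcendental meromorphic function and let $a_1,\dots,a_q$ be distinct meromorphic functions with $T(r,a_j)=o(T(r,f))$. Then \eqref{nev} holds.
\end{thmAA}

The two deformations are closely related. A slowly moving value stays locally in a small disk, and Yamanoi's proof rests on Ahlfors's theory of islands over such disks, combined with the geometry of the moduli space of pointed rational curves.

We are concerned with the same problem for holomorphic curves. We write $I(r,u)$ for the mean of a function $u$ over $\{|z|=r\}$. Divisors and finite sets are regarded as measures, and for a measure $\sigma$ we put
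\[
N(r,\sigma)=\int_1^r\sigma(\{|z|\leq t\})\,\frac{dt}{t}.
\]
Let $f\colon\C\to\PP^n$ be holomorphic and let $F=(f_0,\dots,f_n)$ be a reduced representation, so that the $f_i$ are entire and have no common zero. Then $T(r,f)=I(r,\log\|F\|)-\log\|F(0)\|$, and $f$ is transcendental if $T(r,f)/\log r\to\infty$.

A \emph{moving hyperplane} is a holomorphic curve in the dual space. We identify it with a vector $a$ of meromorphic functions, one of which is equal to~$1$, and denote a reduced representation by~$\tilde a$. It is \emph{slowly moving} if $T(r,a)=o(T(r,f))$. Given moving hyperplanes $a_1,\dots,a_q$, let $K$ be the field generated over $\C$ by their coordinates. A set $J\subset\{1,\dots,q\}$ is \emph{independent} if the $a_j$ with $j\in J$ are linearly independent over~$K$. The hyperplanes are in \emph{general position} if all sets of at most $n+1$ indices are independent.

Let $\langle\cdot,\cdot\rangle$ be the standard bilinear pairing. If $\langle a_j,F\rangle\not\equiv0$, we denote by $\mu_j(z)$ the order of $\langle\tilde a_j,F\rangle$ at $z$ and put
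\[
N^{[k]}(r,a_j)=N(r,\min\{\mu_j,k\}),\qquad
\lambda_j=\log\frac{\|\tilde a_j\|\,\|F\|}{|\langle\tilde a_j,F\rangle|}\geq 0 .
\]
The first main theorem says that
\begin{equation}\label{fmt}
I(r,\lambda_j)+N(r,\mu_j)=T(r,f)+T(r,a_j)+O(1).
\end{equation}
The analogue of Theorem~A is due to Cartan~\cite{Cartan}.

\begin{thmB}
Let $f\colon\C\to\PP^n$ be a transcendental holomorphic curve which lies in no hyperplane, and let $a_1,\dots,a_q$ be fixed hyperplanes in general position. Then
\begin{equation}\label{cartan}
(q-n-1)T(r,f)\leq\sum_{j=1}^qN^{[n]}(r,a_j)+o(T(r,f)).
\end{equation}
\end{thmB}

It has long been asked whether there is a Theorem~B$'$. The earlier results are of two kinds. Those of the first kind keep the coefficient and give up the truncation. Ru and Stoll~\cite{RS1,RS2} obtained the coefficient $q-n-1-\varepsilon$ with untruncated counting functions, and this method permits a truncation at a level which tends to infinity as $\varepsilon\to0$; see~\cite{DT}. Those of the second kind keep the level $n$ and give up the coefficient; see Ru~\cite{Ru}, Ru and Wang~\cite{RW}, Thai and Quang~\cite{TQ} and Quang~\cite{Quang}. For $n\geq2$ the best coefficient known to us in results of this kind is $q/(n+2)$.

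Our first result says that nothing has to be given up.

\begin{theorem}\label{thm1}
Let $f\colon\C\to\PP^n$ be a transcendental holomorphic curve and let $a_1,\dots,a_q$ be slowly moving hyperplanes in general position. Suppose that $f_0,\dots,f_n$ are linearly independent over~$K$. Then \eqref{cartan} holds.
\end{theorem}

\begin{remark0}
The coefficient and the truncation level are best possible even for fixed hyperplanes. For the level, take $F=(1,g,\dots,g^n)$ with $g$ transcendental entire, and choose $a_j$ such that $\langle a_j,F\rangle=(g-j)^n$. Then \eqref{cartan} fails with $N^{[n-1]}$ in place of $N^{[n]}$ once $q>n(n+1)$.
\end{remark0}

Cartan conjectured an extension of Theorem~B to degenerate curves, which was proved by Nochka~\cite{Nochka}. It also carries over unchanged. Theorem~\ref{thm1} is the case $k=n$ of the next result.

\begin{theorem}\label{thm2}
Let $f\colon\C\to\PP^n$ be a transcendental holomorphic curve and let $a_1,\dots,a_q$ be slowly moving hyperplanes in general position, with $\langle a_j,F\rangle\not\equiv0$ for all~$j$. Let $k+1$ be the dimension of the vector space spanned by $f_0,\dots,f_n$ over~$K$. Then
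\[
(q-2n+k-1)T(r,f)\leq\sum_{j=1}^qN^{[k]}(r,a_j)+o(T(r,f)).
\]
\end{theorem}

This gives the following result on totally ramified moving hyperplanes.

\begin{theorem}\label{thm3}
In the situation of Theorem~\ref{thm2}, suppose that all but finitely many zeros of $\langle\tilde a_j,F\rangle$ have multiplicity at least $m_j\in\N\cup\{\infty\}$. Then
\[
\sum_{j=1}^q\Bigl(1-\frac{k}{m_j}\Bigr)\leq 2n-k+1.
\]
\end{theorem}

These theorems follow from an estimate which needs neither general position nor slow growth, and in which only finitely many linear relations have to be excluded. Put $T_a(r)=\sum_jT(r,a_j)$ and
\[
\lambda(z)=\max_J\sum_{j\in J}\lambda_j(z),\qquad
\nu(z)=\max_J\sum_{j\in J}(\mu_j(z)-n)^+,
\]
where $J$ runs through the independent sets.

\begin{theorem}\label{thm4}
Let $a_1,\dots,a_q$ be moving hyperplanes in $\PP^n$ and let $\varepsilon>0$. Then there is a finite set $S\subset K^{n+1}\setminus\{0\}$, containing $a_1,\dots,a_q$, with the following property. If $f\colon\C\to\PP^n$ is holomorphic and $\langle e,F\rangle\not\equiv0$ for all $e\in S$, then
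\begin{equation}\label{general}
I(r,\lambda)+N(r,\nu)\leq(n+1+\varepsilon)T(r,f)+O(T_a(r)+\log r)
\end{equation}
as $r\to\infty$ outside a set of finite measure. This set does not depend on~$\varepsilon$.
\end{theorem}

For fixed hyperplanes, the formulation with a maximum over independent sets and the finiteness of the set of exceptional hyperplanes go back to Vojta~\cite{Vojta97}.

The proof uses neither Theorem~A$'$ nor Ahlfors's theory. We express \eqref{general} as a maximum principle for a potential. If this principle fails, we rescale near a maximum point. In the limit the hyperplanes no longer move, and Wronskians of at most $n+1$ functions produce a subharmonic function which contradicts Liouville's theorem. There are two difficulties. The limit may be linearly degenerate although $f$ is not. This is overcome by building the potential from a supermodular approximation to the rank function, constructed from heights of rational subspaces. Moreover, multiple zeros belonging to different hyperplanes may collide in the limit. This is the subject of Lemma~\ref{cluster}.

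Several ingredients have earlier sources. The reduction of a deformed statement to the undeformed one by rescaling follows~\cite{Bergweiler,Zalcman}, and the potential-theoretic viewpoint is that of Eremenko and Sodin~\cite{ES}. The spaces $\mathcal L_i$ below are those of Steinmetz~\cite{Steinmetz}, taken over~$\Q$. The potential is a Choquet integral, or Lov\'asz extension~\cite{Lovasz}. Harder--Narasimhan filtrations were used in related problems in~\cite{FW,Vojta07}, and the induction in Lemma~\ref{cluster} is an analysis of bubble trees of the kind familiar from Gromov's compactness theorem.

Since we argue by compactness, we get no bound for the constant in~\eqref{general}.

\begin{question}
How does the best coefficient of $T_a(r)$ in \eqref{general} depend on $n$, $q$ and~$\varepsilon$?
\end{question}

\section{Results used in the proofs}

Open and closed disks are denoted by $D(z,r)$ and $\overline D(z,r)$. Riesz measures are normalized so that $\log|z|$ has mass~$1$. We start with two standard facts about functions which omit three values.

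\begin{lemma}\label{schottky}
If $g$ is holomorphic in $D(z,\rho)$ and omits $0$ and $1$, then
\[
\left|\frac{g^{(j)}(z)}{g(z)}\right|\leq C_j\left(\frac{1+\bigl|\log|g(z)|\bigr|}{\rho}\right)^j,
\]
where $C_j$ depends only on~$j$.
\end{lemma}

\begin{proof}
Schottky's theorem in the form given in~\cite{Ahlfors38}, applied to $g$ and $1/g$, shows that $|\log|g||\leq C(1+|\log|g(z)||)$ in $D(z,\rho/2)$. Now estimate the derivatives of $\log g$ at $z$ in terms of its real part.
\end{proof}

\begin{lemma}\label{annulus}
For every $\varepsilon>0$ there exists $L\geq3$ such that if $g$ is holomorphic and omits $0$ and $1$ in $\{s<|z|<t\}$, where $s\geq0$, then the image of $\{z\neq0\colon Ls\leq|z|\leq t/L\}$ has spherical diameter at most~$\varepsilon$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. A function omitting three values in $\C\setminus\{0\}$ is constant. By Montel's theorem we can therefore choose $L$ such that each circle around $0$ in the smaller annulus is mapped into a closed spherical disk of radius $\varepsilon/4$. Take two such circles and the corresponding disks $D_1$ and $D_2$. The complement of $D_1\cup D_2$ is connected and contains one of the points $0,1,\infty$. By the argument principle, $g$ takes no value of this complement between the two circles. The image of the closed annulus between them is thus a connected subset of $D_1\cup D_2$.
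\end{proof}

The next lemma is a covering lemma of Vitali type.

\begin{lemma}\label{net}
Let $\sigma$ be a non-negative divisor with finite support and let $M\in\N$. Then there exists $Y\subset\supp\sigma$ such that $N(r,Y)\leq N(r,\sigma)/M$ for $r\geq 1$, and such that $\sigma(\overline D(z,s))<M$ whenever $\overline D(z,3s)\cap Y=\emptyset$.
\end{lemma}

\begin{proof}
Choose subsets $Z_1,Z_2,\dots$ of $\supp\sigma$ successively, for as long as possible, such that $Z_i$ has the least diameter among the subsets of mass at least $M$ which are disjoint from $Z_1,\dots,Z_{i-1}$. Let $Y$ consist of one point of maximal modulus from each~$Z_i$. The first assertion is clear. If $\sigma(\overline D(z,s))\geq M$, then $\overline D(z,s)$ meets some $Z_i$. The first such $Z_i$ has diameter at most $2s$ and hence lies in $\overline D(z,3s)$.
\end{proof}

For a subspace $P$ of $\Q^D$, let $\hgt(P)$ be the logarithm of the covolume of the lattice $P\cap\Z^D$ in its real span, with $\hgt(\{0\})=0$. The following facts can be found in \cite[Chapter~I]{Schmidt}. The inequality is due to Schmidt and to Struppeck and Vaaler~\cite{SV}.

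\begin{lemma}\label{height}
We have $\hgt(P)\geq0$, only finitely many subspaces of $\Q^D$ have height below a given bound, and
\[
\hgt(P+P')+\hgt(P\cap P')\leq\hgt(P)+\hgt(P').
\]
\end{lemma}

We use the Harder--Narasimhan filtration in the following form.

\begin{lemma}\label{hn}
Let $\psi$ be a non-decreasing real function on the set of subspaces of a finite-dimensional vector space $\cH$. Suppose that $\psi$ takes finitely many values, that $\psi(\{0\})=0$ and that
\[
\psi(X+X')+\psi(X\cap X')\geq\psi(X)+\psi(X').
\]
Then there are finitely many non-zero subspaces $V$ and numbers $\gamma_V>0$ such that $\psi(X)\leq\sum_V\gamma_V\dim(V\cap X)$ for all $X$, with equality for $X=\cH$.
\end{lemma}

\begin{proof}
Put $V_0=\{0\}$. As long as $V_{i-1}\neq\cH$, choose $V_i\supsetneq V_{i-1}$ such that
\[
t_i=\frac{\psi(V_i)-\psi(V_{i-1})}{\dim V_i-\dim V_{i-1}}
\]
is maximal. Then $t_1\geq t_2\geq\dots\geq0$ and
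\begin{align*}
\psi(X\cap V_i)-\psi(X\cap V_{i-1})&\leq\psi((X\cap V_i)+V_{i-1})-\psi(V_{i-1})\\
&\leq t_i\bigl(\dim(X\cap V_i)-\dim(X\cap V_{i-1})\bigr),
\end{align*}
with equality for $X=\cH$. Sum over $i$ and put $\gamma_{V_i}=t_i-t_{i+1}$, where $t_{i+1}=0$ if $V_i=\cH$. Spaces of weight $0$ are discarded.
\end{proof}

The exact truncation level will come from an elementary inequality.

\begin{lemma}\label{quadratic}
Let $\ell\geq2$ and let $1\leq k_i\leq k\leq k_1+\dots+k_\ell$ for $1\leq i\leq \ell$. If $0\leq\beta\leq k$ and $0\leq x_i\leq k_i$, then
\[
\sum_{i=1}^\ell(2\beta x_i-x_i^2)-\beta^2\leq\Bigl(\sum_{i=1}^\ell k_i-k\Bigr)\beta+\sum_{i=1}^\ell(k-k_i)x_i .
\]
\end{lemma}

\begin{proof}
Put $x=(\beta,x_1,\dots,x_\ell)$ and $y=(k,k_1,\dots,k_\ell)$. The left side is the quadratic form $Q(x,x)=(\ell-1)\beta^2-\sum_i(\beta-x_i)^2$, and the right side is $Q(x,y)$. As a linear form in $x$, the latter has non-negative coefficients, not all zero. Hence $0\leq Q(x,y)\leq Q(y,y)$ and $Q(y,y)>0$. Since $Q$ has signature $(1,\ell)$, the reversed Cauchy--Schwarz inequality gives
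\[
Q(x,x)Q(y,y)\leq Q(x,y)^2\leq Q(x,y)Q(y,y).\qedhere
\]
\end{proof}

Nochka's weights \cite{Nochka} are needed only to pass from Theorem~\ref{thm4} to Theorem~\ref{thm2}; see \cite[Section~4.1]{NW}.

\begin{lemma}\label{nochka}
Let $1\leq k\leq n$ and $q>2n-k+1$. Let $q$ non-zero vectors in $\C^{k+1}$ be given, any $n+1$ of which span $\C^{k+1}$. Then there exist $\theta>0$ and $\theta_1,\dots,\theta_q\in[0,\theta]$ such that
\[
\sum_{j=1}^q\theta_j=\theta\,(q-2n+k-1)+k+1
\]
and such that the following holds. For every set $B$ of $n+1$ indices and all $t_j\geq0$ there is a subset $J$ of $B$, belonging to linearly independent vectors, with $\sum_{j\in B}\theta_jt_j\leq\sum_{j\in J}t_j$.
\end{lemma}

\section{Proofs of Theorems \ref{thm1}--\ref{thm4}}

Most of this section is devoted to Theorem~\ref{thm4}. We put $c=(n+1)^2$ and fix $\eta>0$ so small that
\begin{equation}\label{kappa}
\kappa:=1-\eta-2c\eta>0\quad\text{and}\quad\frac{n+1+2\eta}{\kappa}<n+1+\varepsilon .
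\end{equation}

\subsection{The set $S$ and the potential}

For $J\subset\{1,\dots,q\}$ let $\rk J$ be the rank over $K$ of the vectors $a_j$ with $j\in J$. Let $\mathcal C\subset K$ be the finite set consisting of $1$ and all coefficients which occur when one of the $a_j$ is expressed by a linearly independent family of them. Let $\mathcal L_i$ be the vector space spanned \emph{over $\Q$} by the products of $i$ elements of~$\mathcal C$. Its dimension grows at most polynomially in~$i$. So we can fix $i$ such that $d=\dim\mathcal L_i$ satisfies $(n+1)\dim\mathcal L_{i+1}\leq(n+1+\eta)d$. Put
\[
E_J=\sum_{j\in J}\mathcal L_i\,a_j\subset K^{n+1}\quad\text{and}\quad E=E_{\{1,\dots,q\}}.
\]
If $J_0$ is a maximal independent subset of $J$, then $E_{J_0}\subset E_J\subset\sum_{j\in J_0}\mathcal L_{i+1}a_j$. Hence
\[
\rk J\leq\frac{\dim_\Q E_J}{d}\leq\rk J+\eta .
\]

Identify $E$ with some $\Q^D$, and choose $\eta'>0$ such that $\eta'\hgt(E_J)\leq\eta$ for all~$J$. For a subspace $P$ of $E$ put
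\[
\psi(P)=\frac{\dim_\Q P}{d}-\eta'\hgt(P).
\]
By Lemma~\ref{height}, only finitely many $P$ satisfy $\psi(P)\geq0$. Let $S$ be a finite subset of $E\setminus\{0\}$ which contains $a_1,\dots,a_q$ and a basis of each such~$P$. This is the set in Theorem~\ref{thm4}. We put $S_J=S\cap E_J$ and $S_j=S_{\{j\}}$. Then $S_J$ spans~$E_J$.

For $A\subset S$ we define
\[
\phi(A)=\max\{\psi(P)\colon P\subset\operatorname{span}_\Q A\}.
\]
Then $\phi$ is non-decreasing, $\phi(\emptyset)=0$, and
\begin{equation}\label{rank}
|\phi(S_J)-\rk J|\leq\eta .
\end{equation}
In particular, $\phi(S)\leq n+1+\eta$. Since $\phi(A)$ depends only on the span of $A$, it follows that for independent $J$ we have
\begin{equation}\label{count}
\phi(A)\geq(1-\eta)\,\#\{j\in J\colon S_j\subset A\}.
\end{equation}
We call $A$ a \emph{flat} if $A=S\cap\operatorname{span}_\Q A$. For flats $A$ and $A'$ we have
\begin{equation}\label{super}
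\phi(A\cup A')+\phi(A\cap A')\geq\phi(A)+\phi(A').
\end{equation}
To see this, let the maxima defining $\phi(A)$ and $\phi(A')$ be attained at $P$ and~$P'$. Clearly $\phi(A\cup A')\geq\psi(P+P')$. Either $\psi(P\cap P')<0$, or $P\cap P'$ has a basis in $S$, which then lies in $A\cap A'$. In both cases $\phi(A\cap A')\geq\psi(P\cap P')$. Now \eqref{super} follows from Lemma~\ref{height}.

Given an enumeration $e_1,e_2,\dots$ of a subset of $S$, we call
\[
\phi(\{e_1,\dots,e_i\})-\phi(\{e_1,\dots,e_{i-1}\})
\]
the \emph{weight} of $e_i$ in this enumeration.

From now on $f$ is as in Theorem~\ref{thm4}. Let $H$ be an entire function with the smallest zero divisor for which all vectors $He$ with $e\in S$ are entire. Put
\[
g_e=\langle He,F\rangle,\qquad u_A=\max_{e\in A}\log|g_e|,\qquad
u=\log\|F\|+\max_{e\in S}\log\|He\| .
\]
Then $u_A\leq u$. As each element of $K$ has characteristic $O(T_a(r)+1)$, we have
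\begin{equation}\label{umean}
I(r,u)\leq T(r,f)+O(T_a(r)+1).
\end{equation}
If $e\in S_j$, then $He$ is the product of $\tilde a_j$ and an entire function. Thus
\begin{equation}\label{Sj}
\log|g_e|\leq u-\lambda_j\quad\text{and}\quad\ord_zg_e\geq\mu_j(z)\qquad\text{for } e\in S_j.
\end{equation}

We now define the potential~$w$. Given $z$, enumerate $S$ by increasing $|g_e(z)|$, and let $w(z)$ be the sum of the numbers $\log|g_e(z)|$, each multiplied by the weight of~$e$. If we write $\phi(A)=\sum_{\emptyset\neq A'\subset A}b_{A'}$ by M\"obius inversion, then
\begin{equation}\label{w}
w=\sum_{A\neq\emptyset}b_Au_A=\phi(S)u-\int_0^\infty\phi(\{e\colon\log|g_e|\leq u-t\})\,dt
\end{equation}
outside the zeros of the~$g_e$. By \eqref{count} and \eqref{Sj},
\begin{equation}\label{wupper}
w\leq\phi(S)u-(1-\eta)\lambda .
\end{equation}

For each $z$ we fix an independent set $J(z)$ such that $\mu_j(z)>n$ for $j\in J(z)$ and $\nu(z)=\sum_{j\in J(z)}(\mu_j(z)-n)$. It is empty if and only if $\nu(z)=0$. Again by \eqref{count} and \eqref{Sj},
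\begin{equation}\label{point}
\sum_{t=1}^\infty\phi(\{e\in S_{J(z)}\colon\ord_zg_e\geq t\})\geq(1-\eta)\bigl(\nu(z)+n\,\#J(z)\bigr).
\end{equation}
By \eqref{w}, the same sum with $S$ in place of $S_{J(z)}$ is the coefficient of the logarithmic singularity of $w$ at~$z$. Hence, for every $z_0$,
\begin{equation}\label{lelong}
w(z)\leq\kappa\,\nu(z_0)\log|z-z_0|+O(1)\quad\text{as } z\to z_0 .
\end{equation}

Finally we introduce divisors outside of which Montel's theorem applies. For each subset of $S$ which is linearly dependent over $K$, fix a non-trivial linear relation. Let $\mathcal R$ be the finite set of non-constant functions which are quotients of two non-zero coefficients of one of these relations. Let $(\xi_i)$ be a dense sequence of distinct points in~$\bC$. For $m\in\N$, let $\sigma_m$ be the sum of
\begin{itemize}
\item the zero divisors of the functions $g_e$;
\item the zero divisors of the differences $g_e-g_{e'}\not\equiv0$, one for each unordered pair;
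\item the divisors of the $\xi_i$-points of the functions in $\mathcal R$, for $1\leq i\leq m$.
\end{itemize}
Then $\nu\leq\sigma_m$, and for fixed $m$ we have
\begin{equation}\label{sigma}
N(r,\sigma_m)\leq(\#S)^2\,T(r,f)+O(T_a(r)+1).
\end{equation}
It is essential that the coefficient of $T(r,f)$ does not depend on~$m$.

\subsection{Limits of rescalings}

Let $\Omega\subset\C$ be a domain. A \emph{rescaling on $\Omega$} is a sequence of maps $\alpha_m(\zeta)=z_m+\rho_m\zeta$ with $\rho_m>0$, where $m\to\infty$ through a subset of $\N$, such that $\sigma_m(\alpha_m(B))$ is bounded for each compact $B\subset\Omega$. We attach several objects to a rescaling, passing to subsequences without further mention.

The pull-backs under $\alpha_m$ of $\sigma_m$, of $\nu$ and of the zero divisor of $g_e$ converge to divisors $\sigma_\infty$, $\nu_\infty$ and $d_e$ in~$\Omega$. The set $Z=\supp\sigma_\infty$ is discrete in~$\Omega$. By Montel's theorem, $(g_e/g_{e'})\circ\alpha_m$ converges locally uniformly in $\Omega\setminus Z$ to a limit~$h_{e,e'}$. This limit is a constant in $\bC$ or omits $0$, $1$ and~$\infty$. Unless it is identically $0$ or $\infty$, it is meromorphic in $\Omega$ by Picard's theorem, and its divisor is $d_e-d_{e'}$ by the argument principle.

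Thus $S$ splits into \emph{blocks} $G_1,G_2,\dots$ such that, for $e\in G_l$ and $e'\in G_{l'}$, we have $h_{e,e'}\equiv0$ if and only if $l<l'$. By the Weierstrass theorem there are holomorphic functions $h_e$ in $\Omega$ with zero divisors $d_e$ such that $h_{e,e'}=h_e/h_{e'}$ whenever $e$ and $e'$ are in the same block. If $\Omega=\C$ and $Z$ is finite, then these quotients are rational, again by Picard's theorem. We then take the $h_e$ to be polynomials and call the rescaling \emph{polynomial}.

Let $\cH_{J,l}$ be the complex vector space spanned by the $h_e$ with $e\in S_J\cap G_l$. For a complex vector space $X$ of holomorphic functions in $\Omega$ we put
\begin{align*}
A_{J,l}(X)&=S_J\cap\bigl(G_1\cup\dots\cup G_{l-1}\cup\{e\in G_l\colon h_e\in X\}\bigr),\\
\phi_{J,l}(X)&=\phi(A_{J,l}(X))-\phi(A_{J,l}(\{0\})).
\end{align*}

\begin{lemma}\label{system}
We have $\dim\cH_{J,l}\leq\rk J$. Moreover, there is a finite family $\cV_{J,l}$ of non-zero subspaces $V$ of $\cH_{J,l}$, with weights $\gamma_V>0$, such that
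\begin{equation}\label{total}
\sum_{V\in\cV_{J,l}}\gamma_V\dim V=\phi_{J,l}(\cH_{J,l})
\end{equation}
and such that, for all $X$ and all $J'\subset J$,
\begin{equation}\label{dom}
\phi_{J',l}(X)\leq\sum_{V\in\cV_{J,l}}\gamma_V\dim(V\cap X\cap\cH_{J',l}).
\end{equation}
\end{lemma}

\begin{proof}
For $b\in\mathcal R$, the functions $b\circ\alpha_m$ converge in $\Omega\setminus Z$ by Montel's theorem. A non-constant limit would omit every $\xi_i$ by Hurwitz's theorem, which is impossible. So the limit is constant. Any $\rk J+1$ elements of $S_J\cap G_l$ satisfy one of our fixed relations, say $\sum c_ee=0$. There exists $e_0$ with $c_{e_0}\neq 0$ such that all $(c_e/c_{e_0})\circ\alpha_m$ have finite constant limits. Dividing $\sum c_eg_e=0$ by $c_{e_0}g_{e_0}$ and passing to the limit, we see that the corresponding $h_e$ are linearly dependent over~$\C$. This proves the first claim.

The set $A_{J,l}(X)$ is a flat. Indeed, let $e\in S$ be a rational linear combination of its elements, and let $e_0\in G_l$. Then $e\in S_J$, and $(g_e/g_{e_0})\circ\alpha_m\to h/h_{e_0}$ for some $h\in X$. If $h=0$, then $e$ is in an earlier block. Otherwise $e\in G_l$ and $h_e=h$.

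Now $A_{J,l}(X\cap X')$ is the intersection of $A_{J,l}(X)$ and $A_{J,l}(X')$, and $A_{J,l}(X+X')$ contains their union. By \eqref{super} we may apply Lemma~\ref{hn} to $\phi_{J,l}$ on~$\cH_{J,l}$. This gives \eqref{total}, and \eqref{dom} for $J'=J$. For $J'\subset J$, the flats $A_{J',l}(X)$ and $A_{J,l}(\{0\})$ have intersection $A_{J',l}(\{0\})$, and their union lies in $A_{J,l}(X\cap\cH_{J',l})$. So \eqref{super} gives $\phi_{J',l}(X)\leq\phi_{J,l}(X\cap\cH_{J',l})$, and \eqref{dom} follows.
\end{proof}

Let $\cV_J$ be the disjoint union of the $\cV_{J,l}$, and put $\cV=\cV_{\{1,\dots,q\}}$. We write $\beta_V=\dim V$, and $W_V$ for the Wronskian of a basis of~$V$. Thus $W_V\not\equiv0$, and
\begin{equation}\label{beta}
\beta_V\leq\rk J\quad\text{for }V\in\cV_J,\qquad\sum_{V\in\cV_J}\gamma_V\beta_V=\phi(S_J).
\end{equation}

An enumeration of $S_J$ is \emph{adapted} to $p\in\Omega$ if $e$ precedes $e'$ whenever $h_{e,e'}(p)=0$. So it proceeds by blocks, and within each block by decreasing~$d_e(p)$. Let $\Lambda_J(p)$ be the sum of the $d_e(p)$ for $e\in S_J$, each multiplied by the weight of $e$ in an adapted enumeration. For a polynomial rescaling we define $\Lambda_J(\infty)$ in the same way, with $p=\infty$ and with $\deg h_e$ in place of~$d_e(p)$. In this case the degrees increase within each block. These sums do not depend on the choice of the adapted enumeration.

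\begin{lemma}\label{orders}
Let $J'\subset J$ and $p\in\Omega$. Then there are numbers $x_V$, for $V\in\cV_J$, such that $0\leq x_V\leq\min\{\beta_V,\rk J'\}$, $\sum\gamma_Vx_V=\phi(S_{J'})$ and
\begin{equation}\label{atp}
\Lambda_{J'}(p)\leq\sum_{V\in\cV_J}\gamma_V\Bigl(\ord_pW_V+\beta_Vx_V-\frac{x_V(x_V+1)}2\Bigr).
\end{equation}
For a polynomial rescaling we also have
\begin{equation}\label{atinf}
\Lambda_J(\infty)\geq\sum_{V\in\cV_J}\gamma_V\Bigl(\deg W_V+\frac{\beta_V(\beta_V-1)}2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $X_t$ be the space of functions which vanish at $p$ to order at least $t$, and put $y_t=\sum_l\phi_{J',l}(X_t)$. Then $y_0=\phi(S_{J'})$ and $\Lambda_{J'}(p)=\sum_{t\geq1}y_t$. By Lemma~\ref{system},
\begin{equation}\label{yt}
y_t\leq\min\Bigl\{\phi(S_{J'}),\ \sum_{V\in\cV_J}\gamma_V\min\{\dim(V\cap X_t),\rk J'\}\Bigr\}.
\end{equation}
Let $o_{V,1}>\dots>o_{V,\beta_V}$ be the orders at $p$ of the non-zero elements of~$V$. Consider the pairs $(V,i)$ with $1\leq i\leq\min\{\beta_V,\rk J'\}$ in order of decreasing $o_{V,i}$. Assign to them in turn numbers $x_{V,i}\in[0,1]$, each as large as is compatible with $\sum\gamma_Vx_{V,i}\leq\phi(S_{J'})$. By \eqref{yt} with $t=0$, equality is reached. The sum of $\gamma_Vx_{V,i}$ over the pairs with $o_{V,i}\geq t$ equals the right side of~\eqref{yt}. Hence
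\[
\Lambda_{J'}(p)\leq\sum_V\gamma_V\sum_ix_{V,i}\,o_{V,i}.
\]
Put $x_V=\sum_ix_{V,i}$. The numbers $o_{V,i}-(\beta_V-i)$, for $1\leq i\leq\beta_V$, are non-negative and have sum $\ord_pW_V$. Also $\sum_ii\,x_{V,i}\geq x_V(x_V+1)/2$, since $0\leq x_{V,i}\leq1$. This gives~\eqref{atp}.

For \eqref{atinf}, let $X^t$ be the space of polynomials of degree at most~$t$. By \eqref{total} and \eqref{dom},
\[
\Lambda_J(\infty)=\sum_l\sum_{t\geq0}\bigl(\phi_{J,l}(\cH_{J,l})-\phi_{J,l}(X^t)\bigr)\geq\sum_V\gamma_V\sum_{t\geq0}\bigl(\beta_V-\dim(V\cap X^t)\bigr).
\]
The last inner sum is the sum of the $\beta_V$ distinct degrees occurring in $V$, which is $\deg W_V+\beta_V(\beta_V-1)/2$.
\end{proof}

We can now show that the Wronskians of the limit account for almost all of~$\nu$, no matter how the zeros collide.

\begin{lemma}\label{cluster}
For every rescaling on $\Omega$ and every $p\in\Omega$ we have
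\[
\sum_{V\in\cV}\gamma_V\ord_pW_V\geq\kappa\,\nu_\infty(p).
\]
\end{lemma}

\begin{proof}
We may assume that $\nu_\infty(p)\geq1$. Take a closed disk $B\subset\Omega$ around $p$ containing no other point of $Z$, and call $C_m=\alpha_m(B)\cap\supp\sigma_m$ the \emph{cluster} at~$p$. Then $\alpha_m^{-1}(C_m)$ shrinks to~$p$. We may assume that $\#C_m$ and $J=\bigcup_{z\in C_m}J(z)$ do not depend on~$m$. Put $k=\rk J$ and
\[
s(k)=n+(n-1)+\dots+(n-k+1)=k(n+1)-\frac{k(k+1)}2 .
\]
We show by induction on $\#C_m$, for all rescalings simultaneously, that
\begin{equation}\label{ind}
(1-\eta)\nu_\infty(p)\leq\Lambda_J(p)-s(k)+c\eta\,(2\nu_\infty(p)-1).
\end{equation}

Suppose first that $C_m=\{z_m^*\}$. Then $d_e(p)$ is the order of $g_e$ at $z_m^*$ for large~$m$. If $d_e(p)>d_{e'}(p)$, then $g_e/g_{e'}$ vanishes at $z_m^*$, and Lemma~\ref{annulus}, applied to a punctured disk, gives $h_{e,e'}(p)=0$. Thus $d_e(p)$ is non-increasing along an adapted enumeration. It follows that $\Lambda_J(p)$ is the left side of \eqref{point} for $z=z_m^*$. Since $s(k)\leq kn$ and $s(k)\leq c$, we obtain~\eqref{ind}.

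Now let $\#C_m\geq2$. Choose $z_m^*\in C_m$ and let $\rho_m^*$ be the diameter of~$C_m$. Then $\rho_m^*/\rho_m\to0$, and $\alpha_m^*(\zeta)=z_m^*+\rho_m^*\zeta$ is a polynomial rescaling. We mark the objects belonging to it by an asterisk. We have $\deg h_e^*=d_e(p)$. For some fixed $t>0$, the annulus $\{\rho_m^*<|z-z_m^*|<t\rho_m\}$ does not meet $\supp\sigma_m$. So Lemma~\ref{annulus} gives $h^*_{e,e'}(\infty)=h_{e,e'}(p)$ for all $e$ and~$e'$. Hence the same enumerations are adapted in both cases, and
\begin{equation}\label{neck}
\Lambda_J^*(\infty)=\Lambda_J(p).
\end{equation}
Since $Z^*$ has at least two points, $C_m$ splits into smaller clusters. Let $p_1,\dots,p_\ell$ be the points where $\nu_\infty^*>0$, let $J_1,\dots,J_\ell$ be the index sets of their clusters, and put $k_i=\rk J_i$ and $\bar k=\sum k_i$. Then $\nu_\infty(p)=\sum\nu_\infty^*(p_i)$ and $J=\bigcup J_i$, so that $1\leq k_i\leq k\leq\bar k$. By \eqref{neck} and the induction hypothesis, \eqref{ind} follows once we know that
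\begin{equation}\label{step}
\sum_{i=1}^\ell\Lambda^*_{J_i}(p_i)-\Lambda_J^*(\infty)\leq\sum_{i=1}^\ell s(k_i)-s(k)+c\eta(\ell-1).
\end{equation}

Apply Lemma~\ref{orders} to $J_i\subset J$ at $p_i$, and denote the resulting numbers by $x_V^{(i)}$. As $\sum_i\ord_{p_i}W_V\leq\deg W_V$, the left side of \eqref{step} is at most
\[
\frac12\sum_{V\in\cV_J^*}\gamma_V\Bigl(\sum_i\bigl(2\beta_Vx_V^{(i)}-(x_V^{(i)})^2\bigr)-\beta_V^2+\beta_V-\sum_ix_V^{(i)}\Bigr).
\]
If $\ell=1$, then $J_1=J$, which forces $x_V^{(1)}=\beta_V$ by~\eqref{beta}. So this expression vanishes and \eqref{step} holds. If $\ell\geq2$, then Lemma~\ref{quadratic}, \eqref{beta} and \eqref{rank} show that it is at most
\begin{align*}
&\frac12\Bigl((\bar k-k+1)\phi(S_J)+\sum_i(k-k_i-1)\phi(S_{J_i})\Bigr)\\
&\qquad\leq k(\bar k-k)+\frac{k(k+1)}2-\sum_i\frac{k_i(k_i+1)}2+(n+1)\ell\eta .
\end{align*}
Since $k\leq n+1$ and $(n+1)\ell\leq c(\ell-1)$, this gives \eqref{step}. Thus \eqref{ind} is proved.

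Finally we apply Lemma~\ref{orders} to $J\subset\{1,\dots,q\}$ and the original rescaling. For $0\leq\beta\leq n+1$ and $0\leq x\leq k$ we have
\[
2\beta x-x^2\leq k\beta+(n+1-k)x .
\]
This is Lemma~\ref{quadratic} for the vectors $(\beta,x,\beta)$ and $(n+1,k,n+1)$. Hence
\[
\Lambda_J(p)-\sum_{V\in\cV}\gamma_V\ord_pW_V\leq\frac{k\phi(S)+(n-k)\phi(S_J)}2\leq s(k)+c\eta .
\]
Together with \eqref{ind} and the definition of $\kappa$ this proves the lemma.
\end{proof}

We also need an upper bound for the Wronskians. For $\zeta\in\Omega\setminus Z$, enumerate $S$ by blocks, and within each block by increasing $|h_e(\zeta)|$. Let $w_\infty(\zeta)$ be the sum of the numbers $\log|h_e(\zeta)|$, each multiplied by the weight of~$e$. We also put
\[
\Theta=\sum_l\sum_{e,e'\in G_l}\bigl|\log|h_e/h_{e'}|\bigr|\quad\text{and}\quad c_0=\sum_{V\in\cV}\gamma_V\frac{\beta_V(\beta_V-1)}2 .
\]
The functions $w_\infty$ and $\Theta$ are continuous in $\Omega\setminus Z$, and $c_0\leq n\phi(S)/2<c$ by~\eqref{beta}.

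\begin{lemma}\label{wronskian}
For every rescaling there is a constant $C$ such that if $D(\zeta,\rho)\subset\Omega\setminus Z$, then
\[
\sum_{V\in\cV}\gamma_V\log|W_V(\zeta)|\leq w_\infty(\zeta)+c_0\log\frac{1+\Theta(\zeta)}{\rho}+C.
\]
\end{lemma}

\begin{proof}
Let $J=\{1,\dots,q\}$, let $e_1,e_2,\dots$ be the enumeration of a block $G_l$ used for $w_\infty(\zeta)$, and let $X_i$ be the span of $h_{e_1},\dots,h_{e_i}$. For $V\in\cV_{J,l}$ put $n_{V,i}=\dim(V\cap X_i)$, and choose a basis of $V$ which contains a basis of each $V\cap X_i$. As there are finitely many enumerations, finitely many such bases suffice for all~$\zeta$. If a basis element $h$ lies in $X_i$, then Lemma~\ref{schottky} gives, for $0\leq j\leq n$,
\[
\Bigl|\Bigl(\frac{h}{h_{e_1}}\Bigr)^{(j)}(\zeta)\Bigr|\leq C\Bigl(\frac{1+\Theta(\zeta)}\rho\Bigr)^j\,\Bigl|\frac{h_{e_i}(\zeta)}{h_{e_1}(\zeta)}\Bigr| .
\]
Dividing all basis elements by $h_{e_1}$ divides the Wronskian by $h_{e_1}^{\beta_V}$. Hence
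\[
\log|W_V(\zeta)|\leq\sum_i(n_{V,i}-n_{V,i-1})\log|h_{e_i}(\zeta)|+\binom{\beta_V}{2}\log\frac{1+\Theta(\zeta)}\rho+C .
\]
The sum of the weights of $e_1,\dots,e_i$ is at most $\phi_{J,l}(X_i)\leq\sum_V\gamma_Vn_{V,i}$, with equality for the last~$i$. Since $|h_{e_i}(\zeta)|$ increases with $i$, summation by parts shows that $\sum_V\gamma_V\sum_i(n_{V,i}-n_{V,i-1})\log|h_{e_i}(\zeta)|$ does not exceed the contribution of $G_l$ to $w_\infty(\zeta)$. It remains to sum over~$l$.
\end{proof}

\subsection{A maximum principle}

Fix $\delta>0$ and $M\in\N$ such that
\begin{equation}\label{deltaM}
(2\delta+c/M)(\#S)^2\leq\eta,
\end{equation}
and consider the subharmonic function $v=\sum_{e,e'\in S}u_{\{e,e'\}}$.

Let $m\geq3$, $0<\tau\leq1/m$ and $r>2$, and suppose that $\supp\sigma_m$ does not meet $\{|z|=r\}$. Put $R=r+\tau^2$. Let $Y$ be the set which Lemma~\ref{net} provides for the restriction of $\sigma_m$ to $\overline D(0,R)$, and put
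\[
\Gamma=Y\cup\{|z|\geq R\},\qquad\Sigma=\supp\sigma_m\cup\{|z|\geq R\}.
\]
Let $\omega$ be the restriction to $\{r-\tau<|z|<r\}$ of the Riesz measure of $\sum_A|b_A|u_A$. In $\overline D(0,r)$ we define
\begin{equation}\label{Phi}
\Phi=w+\delta v+\Pi-c\log\dist(\cdot,\Gamma).
\end{equation}
Here $\Pi$ is the logarithmic potential of the restriction to $D(0,r)$ of the signed measure
\begin{equation}\label{charge}
\delta\sigma_m-\kappa\nu+cY+\omega,
\end{equation}
plus the harmonic function which makes $\Phi$ vanish on $\{|z|=r\}$.

The potential of $\omega$ is continuous outside $\supp\sigma_m$, since it is one of two upper semicontinuous summands of $\sum|b_A|u_A$, which is continuous there. So $\Phi$ is well defined and continuous in $\overline D(0,r)\setminus\Sigma$. By \eqref{lelong} it tends to $-\infty$ at the points of $\Sigma\cap D(0,r)$. The function $\Phi-w$ is subharmonic in $D(0,r)\setminus\Sigma$. By the choice of $\omega$, the function $\Phi$ itself is subharmonic in $\{r-\tau<|z|<r\}$.

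\begin{lemma}\label{maximum}
There exists $m$ such that $\Phi\leq0$ for all $r$ and $\tau$ as above.
\end{lemma}

\begin{proof}
Otherwise there are, for every $m$, values $r$ and $\tau$ for which $\Phi$ has a positive maximum. It is attained at a point $z_m$ with $|z_m|\leq r-\tau$. We do not display the dependence of $r,\tau,R,\Gamma,\Sigma,\Pi$ and $\Phi$ on~$m$. Limits of closed sets are taken in the Hausdorff metric of the sphere.

\emph{Step 1: choice of the rescaling.} Put $\rho_m=\dist(z_m,\Sigma)$ and $\alpha_m(\zeta)=z_m+\rho_m\zeta$. We claim that, after moving $z_m$ if necessary, we have
\begin{equation}\label{almost}
\Phi(z_m)\geq\max\Phi-O(1),\qquad R-|z_m|\geq\tau/2,
\end{equation}
and the limit of $\alpha_m^{-1}(\Sigma)$ contains at least two points of~$\C$.

This limit contains a point of the unit circle. Suppose that it contains no other point of~$\C$. Let $y_m$ be a point of $\Sigma$ nearest to $z_m$, and let $\{s_m<|z-y_m|<t_m\}$ be the largest annulus around $y_m$ which contains $z_m$ and avoids~$\Sigma$. Then $s_m/\rho_m\to0$, $t_m/\rho_m\to\infty$ and $t_m\leq R-|y_m|$. Take $L$ from Lemma~\ref{annulus}, for a number less than the spherical distance between the circles of radii $1$ and $2$ around~$0$. For large $m$ the set
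\[
B_m=\{z\neq y_m\colon Ls_m\leq|z-y_m|\leq t_m/L\}
\]
contains~$z_m$. Since $L\geq3$, its points satisfy $R-|z|\geq(R-|z_m|)/2\geq\tau/2$. In particular $B_m\subset D(0,r)$.

If $|g_e|\leq|g_{e'}|$ at $z_m$, then $|g_e|\leq2|g_{e'}|$ in~$B_m$. So in $B_m$ each $u_A$ differs by at most $\log2$ from one of the harmonic functions $\log|g_e|$. By \eqref{w}, $\Phi$ differs there by $O(1)$ from a subharmonic function. Recall also that $\Phi\to-\infty$ at~$y_m$. Thus we may move $z_m$ to a boundary circle of $B_m$ of positive radius, keeping~\eqref{almost}. The new $\rho_m$ is comparable to $t_m$ or to $s_m$, according to the circle. As $\Sigma$ contains $y_m$ and points at distances $s_m$ and $t_m$ from it, the claim follows.

Let $\Omega$ be the component containing $0$ of the complement of the limit of $\alpha_m^{-1}(\Gamma)$. By Lemma~\ref{net}, $(\alpha_m)$ is a rescaling on $\Omega$, and
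\begin{equation}\label{few}
\#(Z\cap D(\zeta,s))<M\quad\text{if } D(\zeta,4s)\subset\Omega .
\end{equation}
We have $0\notin Z$, and $Z\cup(\C\setminus\Omega)$ contains at least two points.

If $\zeta$ lies in a given compact subset of $\Omega$, then for large $m$, with positive constants $C_1,C_2,C_3$,
\[
R-|\alpha_m(\zeta)|\geq\max\{C_1\rho_m,\ \tau/2-C_2\rho_m\}\geq C_3\tau>\tau^2 .
\]
So $\alpha_m(\zeta)\in D(0,r)$, and we can define
\[
\Psi_m=(w+\delta v+\Pi)\circ\alpha_m-(w+\delta v+\Pi)(z_m).
\]
Put $\Delta(\zeta)=\dist(\zeta,\partial\Omega)$ if $\Omega\neq\C$, and $\Delta\equiv1$ if $\Omega=\C$. By \eqref{almost},
\begin{equation}\label{Psi}
\Psi_m(\zeta)\leq c\log\frac{\dist(\alpha_m(\zeta),\Gamma)}{\dist(z_m,\Gamma)}+C\leq c\log\Delta(\zeta)+C+o(1)
\end{equation}
locally uniformly in~$\Omega$. Here and below, $C$ denotes constants independent of $m$ and~$\zeta$.

\emph{Step 2: a subharmonic function.} Choose an element $e_l$ in each block $G_l$, and put $\chi_{l,m}=\log|(g_{e_l}\circ\alpha_m)/h_{e_l}|$. Locally uniformly in $\Omega\setminus Z$ we have
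\[
\log|g_e\circ\alpha_m|=\log|h_e|+\chi_{l,m}+o(1)\quad\text{for } e\in G_l,
\]
and for large $m$ the functions from an earlier block are smaller than those from a later one. We insert this in the definitions of $w$ and~$v$. For the terms of $v$ with $e$ and $e'$ in the same block we use $\max\{x,y\}=(x+y+|x-y|)/2$. We obtain
\begin{equation}\label{Xi}
\Psi_m=w_\infty+\frac\delta2\Theta+\Xi_m+o(1),
\end{equation}
where $\Xi_m$ is the sum of $\Pi\circ\alpha_m$, a constant, a linear combination of the $\chi_{l,m}$, and a linear combination of the $\log|h_e|$ with non-negative coefficients. The coefficients in both combinations do not depend on~$m$.

On each relatively compact subdomain of $\Omega\setminus Z$ the functions $\Xi_m$ are subharmonic for large $m$, and uniformly bounded above by~\eqref{Psi}. Moreover, $\Xi_m(0)$ is bounded since $\Psi_m(0)=0$. So a subsequence converges in $L^1_{\rm loc}(\Omega\setminus Z)$ to a subharmonic function $\Xi\not\equiv-\infty$; see \cite[Theorem~4.1.9]{Hormander}. By \eqref{Psi}, \eqref{Xi} and the sub-mean value property,
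\begin{equation}\label{Xibound}
\Xi+w_\infty+\frac\delta2\Theta\leq c\log\Delta+C\quad\text{in }\Omega\setminus Z.
\end{equation}

Let $p\in Z$. In a small disk around $p$, the function $\Xi_m$ is the sum of a subharmonic function and the potential of the point masses coming from $\delta\sigma_m-\kappa\nu$ and from the~$\chi_{l,m}$. These masses have bounded total variation and their supports shrink to~$p$. Those of each $\chi_{l,m}$ add up to~$0$. Hence their potential tends to $(\delta\sigma_\infty(p)-\kappa\nu_\infty(p))\log|\zeta-p|$, locally uniformly for $\zeta\neq p$. The subharmonic summand is uniformly bounded above on the boundary of the disk, and hence inside. Therefore
\[
\Xi(\zeta)\leq(\delta-\kappa\nu_\infty(p))\log|\zeta-p|+O(1)\quad\text{as }\zeta\to p .
\]
By Lemma~\ref{cluster}, the function
\[
U=\Xi+\sum_{V\in\cV}\gamma_V\log|W_V|
\]
tends to $-\infty$ at each point of~$Z$. So $U$ is subharmonic in $\Omega$, $U=-\infty$ on $Z$, and $U\not\equiv-\infty$. Since $c_0\log(1+\Theta)\leq\delta\Theta/2+C$, Lemma~\ref{wronskian} and \eqref{Xibound} give
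\begin{equation}\label{Ubound}
U(\zeta)\leq c\log\Delta(\zeta)-c_0\log\rho+C\quad\text{if } D(\zeta,\rho)\subset\Omega\setminus Z .
\end{equation}

\emph{Step 3: the contradiction.} Suppose that $\Omega=\C$. Then $Z$ is finite by \eqref{few}, and not empty. By \eqref{Ubound} with $\rho=1$, the function $U$ is bounded above near~$\infty$. So it is constant. This is impossible since $U=-\infty$ on~$Z$.

Suppose that $\Omega\neq\C$, and let $\zeta\in\Omega$. By \eqref{few} there is a circle around $\zeta$ of radius less than $\Delta(\zeta)/4$ whose distance from $Z$ is at least $\Delta(\zeta)/(8M)$. We apply \eqref{Ubound} on this circle. The maximum principle then gives
\[
U(\zeta)\leq(c-c_0)\log\Delta(\zeta)+C .
\]
As $c>c_0$, we get a subharmonic function in $\C$ by putting $U=-\infty$ outside~$\Omega$. Choose $p_1\in\C\setminus\Omega$ and a different point $p_2\in Z\cup(\C\setminus\Omega)$. The function $U(\zeta)-(c-c_0)\log|\zeta-p_1|$ is subharmonic and bounded above in $\C\setminus\{p_1\}$, and hence constant. But it equals $-\infty$ at $p_2$ and is not identically $-\infty$. This is again a contradiction.
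\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm4}]
Fix $m$ as in Lemma~\ref{maximum} and put $T^*(r)=T(r,f)+T_a(r)+2$. By Borel's lemma \cite[Lemma~2.4]{Hayman}, the closed set $\mathcal E$ of all $r\geq 1$ for which $T^*(r+1/T^*(r))\geq2T^*(r)$ has finite measure. It does not depend on~$\varepsilon$. Let $r\notin\mathcal E$ be large. By continuity we may assume that $\supp\sigma_m$ does not meet $\{|z|=r\}$. We take $\tau=1/(mT^*(r)^2)$, so that $R\leq r+1/(2T^*(r))$.

The counting functions of $\sigma_m$ and of the Riesz measures of the $u_A$ are $O(T^*)$. As $r\notin\mathcal E$, these measures have mass $O(rT^*(r)^2)$ in $\overline D(0,R)$. Thus $\#Y=O(rT^*(r)^2)$ and
\[
N(r,\omega)\leq O(rT^*(r)^2)\log\frac r{r-\tau}=O(1).
\]
For $0<t\leq 1$, the part of $\{|z|=r\}$ where $\dist(z,Y)<t$ has normalized measure at most $t\,\#Y$. It follows that
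\[
I(r,-\log\dist(\cdot,\Gamma))\leq\log\frac1{\tau^2}+\log^+\#Y+1=O(\log r+\log T^*(r)).
\]
On the unit circle we have $\dist(\cdot,\Gamma)\leq R$.

Lemma~\ref{maximum} gives $I(1,\Phi)\leq0=I(r,\Phi)$. By Jensen's formula, $I(r,\Pi)-I(1,\Pi)$ is the counting function of the measure~\eqref{charge}. With Lemma~\ref{net} we conclude that
\[
\kappa N(r,\nu)\leq I(r,w)+\delta I(r,v)+\Bigl(\delta+\frac cM\Bigr)N(r,\sigma_m)+O(\log r+\log T^*(r)).
\]
We have $v\leq(\#S)^2u$ and $\kappa\leq1-\eta$. So \eqref{umean}, \eqref{wupper}, \eqref{sigma} and \eqref{deltaM} give
\[
\kappa\bigl(I(r,\lambda)+N(r,\nu)\bigr)\leq(n+1+2\eta)T(r,f)+O(T_a(r)+\log r+\log T^*(r)).
\]
Since the second inequality in \eqref{kappa} is strict, the term $\log T^*(r)$ can be absorbed, and \eqref{general} follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
It suffices to prove Theorem~\ref{thm2}, and we may assume that $q>2n-k+1$. Write $T=T(r,f)$. Every element of $K$ has characteristic $o(T)$. In particular $k\geq1$.

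We may assume that $f_0,\dots,f_k$ are linearly independent over~$K$. Write $(f_0,\dots,f_k)=\chi F^*$, where $\chi$ is entire and $F^*$ is a reduced representation of a curve $f^*$ in~$\PP^k$. Then $F=\chi\,\mathbf MF^*$ with a matrix $\mathbf M$ over $K$ of rank $k+1$. As $F$ is reduced, the order of $\chi$ at any point is at most the highest order of a pole of an entry of $\mathbf M$ there. Hence the zeros of $\chi$ have counting function $o(T)$, and $T(r,f^*)=T+o(T)$.

The vectors $a_j^*=a_j\mathbf M\in K^{k+1}$ satisfy $\chi\langle a_j^*,F^*\rangle=\langle a_j,F\rangle\not\equiv0$. They define slowly moving hyperplanes in $\PP^k$, whose truncated counting functions for $f^*$ differ from $N^{[k]}(r,a_j)$ by~$o(T)$. From now on $\lambda_j,\mu_j,\lambda$ and $\nu$ refer to $f^*$ and the $a_j^*$, with $k$ in place of~$n$. The hypothesis of Theorem~\ref{thm4} holds for every $\varepsilon$, and $\log r=o(T)$. Thus, outside a set of finite measure,
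\begin{equation}\label{last}
I(r,\lambda)+N(r,\nu)\leq(k+1)T+o(T).
\end{equation}

If $B$ is a set of $n+1$ indices, then the $a_j^*$ with $j\in B$ span $K^{k+1}$. So the coordinates of $F^*$ are linear combinations over $K$ of the corresponding $\langle a_j^*,F^*\rangle$. This gives
\begin{equation}\label{mins}
I\Bigl(r,\min_{j\in B}\lambda_j\Bigr)+N\Bigl(r,\min_{j\in B}\mu_j\Bigr)=o(T).
\end{equation}
Choose a point at which all non-zero minors of the matrix with rows $a_j^*$ are finite and non-zero. Apply Lemma~\ref{nochka} to the values of the $a_j^*$ at this point. For each $z$ we use the lemma with the $n+1$ largest of the numbers $\lambda_j(z)$, and again with the $n+1$ largest of the numbers $(\mu_j(z)-k)^+$. By \eqref{mins} the remaining terms contribute~$o(T)$. So \eqref{last} yields
\[
\sum_{j=1}^q\theta_j\bigl(I(r,\lambda_j)+N(r,\mu_j)-N^{[k]}(r,a_j)\bigr)\leq(k+1)T+o(T).
\]
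By \eqref{fmt} this means that
\[
\theta\,(q-2n+k-1)T\leq\sum_{j=1}^q\theta_jN^{[k]}(r,a_j)+o(T).
\]
Since $\theta_j\leq\theta$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The hypothesis and \eqref{fmt} give
\[
N^{[k]}(r,a_j)\leq\frac k{m_j}N(r,\mu_j)+O(\log r)\leq\Bigl(\frac k{m_j}+o(1)\Bigr)T(r,f).
\]
Now apply Theorem~\ref{thm2}.
\end{proof}

\end{document}
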